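# The p-adic homotopy type of configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $E_\infty$-algebra of cochains of a simply connected closed topological manifold, with coefficients in $\overline{\mathbb F}_p$, determines the cochain algebras of all its configuration spaces. This holds for every prime, equivariantly, and also for manifolds with connected boundary. As a consequence, ordered and unordered configuration spaces are homotopy invariants of such topological manifolds in every dimension.

For a manifold $M$, consider
$$\mathrm{Conf}(M,n)=\{(x_1,\dots,x_n)\in M^n\mid x_i\neq x_j \text{ for } i\neq j\}.$$
In characteristic zero, the cochains of $M$ often determine those of $\mathrm{Conf}(M,n)$. For smooth projective varieties this is the content of the model of Križ [Kri] and Totaro [Tot], which underlies computations such as Pagaria's for an elliptic curve [Pag]. Idrissi [Idr1] and Campos–Willwacher [CW] proved it over $\mathbb R$ for simply connected closed smooth manifolds. We prove it in characteristic $p$.

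Fix a prime $p$, put $\mathbf k=\overline{\mathbb F}_p$, and let $C^*$ denote the $E_\infty$-algebra of cochains over $\mathbf k$.

**Theorem A.** Let $M,N$ be compact simply connected topological manifolds of dimension $d\ge4$, both closed or both with nonempty connected boundary. Suppose given an equivalence $C^*(M)\simeq C^*(N)$, together with a compatible equivalence $C^*(\partial M)\simeq C^*(\partial N)$. Then it extends to $\mathfrak S_n$-equivariant equivalences of $E_\infty$-algebras
$$C^*(\mathrm{Conf}(M,n))\simeq C^*(\mathrm{Conf}(N,n)),\qquad n\geq 0,$$
coherently compatible with forgetting and colliding points.

By Mandell's theorem [Man], this says that the $p$-completion of a closed $M$ determines the $p$-completions of its configuration spaces. The manifolds need not be homotopy equivalent, the equivalence need not come from a map of manifolds, and nothing is assumed about tangent bundles. For example, at odd primes the theorem applies to $SU(3)$ and $S^3\times S^5$, and to $Sp(m)$ and $Spin(2m+1)$. The proof does not produce an explicit model.

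Combining all primes gives the homotopy invariance conjecture for topological manifolds.

**Theorem B.** Let $M,N$ be compact simply connected topological manifolds with empty or connected boundary. If $(M,\partial M)\simeq(N,\partial N)$, then $\mathrm{Conf}(M,n)$ and $\mathrm{Conf}(N,n)$ are $\mathfrak S_n$-equivariantly homotopy equivalent for every $n$.

Without simple connectivity this fails [LS]. Invariance after looping is due to Levitt [Lev], and after suspension to Aouina–Klein [AK] and Knudsen [Knu]. Idrissi [Idr2] treats highly connected manifolds and a range of Postnikov sections, and shows that invariance fails in families.

As in [Pag], we handle all $n$ together using the category of finite sets and all maps. A map between completed configuration categories has a derivative (Section 1). Any candidate derivative that is compatible with Atiyah duality can be realized away from one point (Section 2). Surgery then reduces the existence of such derivatives to two low-dimensional examples, which Galois symmetry supplies (Section 3).

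Section 2 adapts Weiss's manifold calculus [Wei] and the Goodwillie–Klein comparison with Poincaré embeddings [GK]. Atiyah duality for systems of configuration spaces appears in [KKM]. Section 3 is modelled on Sullivan's analysis of $G/PL$ and his Galois proof of the Adams conjecture [Sul].

We work in ∞-categories, so limits, colimits and fibres are homotopical. A map is $m$-connected if its fibres are $(m-1)$-connected. A cube is $m$-cartesian if the map from its initial vertex to the limit of the others is $m$-connected. Manifolds are topological and orientable, and configurations lie in the interior.

## 1. Completed configuration categories

### Completion

A *$p$-adic space* is an object of the opposite of the category of $E_\infty$-algebras over $\mathbf k$. A space $Z$ gives a $p$-adic space $\widehat Z$ with algebra $C^*(Z)$. The right adjoint takes the space of $\mathbf k$-points, and we suppress it from the notation. For $Z$ simply connected of finite type, these points form the usual $p$-completion [Man].

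A map $Z\to\widehat Z'$ is a *$p$-equivalence* if $\widehat Z\to\widehat Z'$ is an equivalence. By the Eilenberg–Moore theorem, completion preserves pullbacks of fibrations of finite type spaces with trivial monodromy on the cohomology of the fibre.

### Particle maps

Let $\mathrm F$ be the category of finite sets. The configuration category $\mathrm{con}(X)$ of a $d$-manifold is a category over $\mathrm F$ [BW1]. An object over $I$ is an injection $I\to X$. A morphism $s\to t$ over $\alpha$ is a path from $s$ to $t\alpha$ along which points may collide but not separate again.

For $\mathcal C$ over $\mathrm F$ and a chain $\tau=(I_0\to\dots\to I_r)$, let $\mathcal C_\tau$ be the space of lifts of $\tau$. A *multi-disc* is an open subset homeomorphic to a finite disjoint union of copies of $\mathbb R^d$. We use the following facts.

- **(C1)** The space $\mathrm{con}(X)_\tau$ fibres over $\mathrm{Conf}(X,I_r)$, with fibre a product of configuration spaces of $\mathbb R^d$. The slice over $s$ is $\prod_{x\in s}\mathrm{con}(T_xX)$. In a multi-disc, the centres form a terminal object.
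- **(C2)** Fix a basis of $X$ consisting of open discs. The poset of their finite disjoint unions becomes $\mathrm{con}(X)$ after inverting the inclusions that are bijective on $\pi_0$.
- **(C3)** Let $\mathcal U$ be a poset of open sets in which those containing any given finite set form a cofiltered poset. Then $\mathrm{con}(X)_\tau=\operatorname{colim}_{U\in\mathcal U}\mathrm{con}(U)_\tau$.
- **(C4)** The category $\mathrm{con}(X)$ is sifted.

See [BW1, §§3–4] and [AF, Proposition 2.19, Corollary 3.22]. Statements (C2) and (C3) in this generality follow by applying the Seifert–van Kampen theorem [Lur, A.3.1] to the spaces $\mathrm{con}(X)_\tau$.

Call $\mathcal C\to\mathrm F$ *admissible* if injections have cartesian lifts and every morphism over an injection is cartesian. Equivalently, deleting $I_{r-1}$ does not change $\mathcal C_\tau$ when $I_{r-1}\to I_r$ is injective. Let $\mathbf K$ be the category of presheaves $\tau\mapsto\mathcal C_\tau$ of $p$-adic spaces satisfying this condition and the Segal condition. For $X$ of finite type, (C1) shows that termwise completion gives an object $\widehat{\mathrm{con}}(X)$ of $\mathbf K$.

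**Definition 1.1.** A *particle map* $\phi\colon X\rightsquigarrow X'$ of $d$-manifolds is a functor $\mathrm{con}(X)\to\widehat{\mathrm{con}}(X')$ over $\mathrm F$ that induces equivalences on the completed slices over singletons. It *covers* its restriction $f\colon X\to\widehat X'$ to singletons. The family of equivalences of slices is its *derivative* $d\phi$.

The name is borrowed from [KK]. Put $\mathcal A_d=\mathrm{Aut}(\widehat{\mathrm{con}}(\mathbb R^d))$. Its identity component $\mathcal A^0_d$ is a component of a limit of $p$-complete spaces, hence is $p$-complete. So $BSTop(d)\to B\mathcal A^0_d$ factors through the Bousfield completion $BSTop(d)^\wedge_p$.

A map to $BSTop(d)^\wedge_p$ is called a *completed bundle*. A *twisting* $\xi\to\xi'$ of completed bundles is a homotopy between the associated maps to $B\mathcal A_d$. For simply connected $X'$, the derivative is a twisting $TX\to f^*TX'$. On two-point configurations, a twisting gives an equivalence of fibrewise completed sphere bundles. In particular it has a degree in $\mathbb Z_p^\times$.

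### Products

**Lemma 1.2.** A particle map $\phi\colon X\rightsquigarrow X'$ and a manifold $Y$, all of finite type, determine $\phi\times Y\colon X\times Y\rightsquigarrow X'\times Y$. This operation extends the product of embeddings. It is coherently associative, and natural in $\phi$ and in open embeddings of $Y$. On the spheres of Euclidean spaces it induces suspension, coherently.

*Proof.* The cartesian product of finite sets makes categories over $\mathrm F$ a closed symmetric monoidal category. If $\mathcal C$ is admissible, so is the internal hom $\mathcal C^{\mathcal B}$, because cartesian lifts can be formed pointwise. Its spaces of lifts are limits of those of $\mathcal C$. The same formula therefore defines $\mathcal C^{\mathcal B}\in\mathbf K$ for $\mathcal C\in\mathbf K$.

Consider triples $(s,t,R)$ with $s\in\mathrm{con}(X)$, $t\in\mathrm{con}(Y)$ and $R\subseteq s\times t$, lying over $R\in\mathrm F$. The triples with $R=s\times t$ form a reflective subcategory, with units over injections. Those where $R$ surjects onto $s$ and $t$ form a coreflective subcategory, with counits over bijections. Hence both subcategories have the same functors to an admissible $\mathcal C$. By the product theorem [BW2, Theorem 1], applied to the second subcategory, these are the functors out of $\mathrm{con}(X\times Y)$. Thus
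$$\mathrm{Map}_{\mathbf K}(\widehat{\mathrm{con}}(X\times Y),\mathcal C)\simeq\mathrm{Map}_{\mathbf K}(\widehat{\mathrm{con}}(X),\mathcal C^{\mathrm{con}(Y)}).$$
The Yoneda lemma gives the operation and its coherences.

For the last claim, let $\mathcal B^{(2)}$ be the category of objects of $\mathcal B$ with two marked elements, and let $\mathcal B^{\neq}$ be the sieve where they are distinct. The functor $\mathrm{Th}(\mathcal B)=|\mathcal B^{(2)}|/|\mathcal B^{\neq}|$ preserves colimits, takes products to smash products, and sends $\mathrm{con}(\mathbb R^d)$ to $S^d$. Its right adjoint $\rho$ takes pointed $p$-adic spaces to $\mathbf K$ and satisfies $\rho(Z)^{\mathcal B}=\rho(\mathrm{Map}_*(\mathrm{Th}\,\mathcal B,Z))$. Apply the Yoneda lemma again. ∎

### Complements

Let $X'$ be simply connected and put $\mathcal C=\widehat{\mathrm{con}}(X')$. For $y\in\mathcal C$, let $\mathcal C\setminus y\in\mathbf K$ be the category of configurations disjoint from $y$, defined as a fibre of the forgetful map. Write $X'\setminus y$ for its singletons. Both depend contravariantly on $y$, by (C1).

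Every $y$ is equivalent to an actual configuration, and then $\mathcal C\setminus y$ is the completed configuration category of the actual complement. Excision gives
$$\operatorname{fib}\big(C^*(X'\setminus y)\to C^*(X'\setminus(y\sqcup t))\big)\simeq\bigoplus_{t}\mathbf k[-d],\tag{1}$$
with generators carried by the slices at the points of $t$.

**Definition 1.3.** Let $X,X'$ be compact simply connected $d$-manifolds, $d\geq3$, and let $U\subseteq\operatorname{int}X$ be open. A *complement structure* for $\phi\colon U\rightsquigarrow X'$ is a family of maps
$$g_s\colon X\setminus s\to X'\setminus\phi(s),$$
natural in $s\in\mathrm{con}(U)$, that extends the maps on $U\setminus s$ given by $\phi$ and such that $g_\emptyset$ is a $p$-equivalence.

By (1), every $g_s$ is then a $p$-equivalence. Put $\mathcal K=\lim_s\mathcal C\setminus\phi(s)$. Its slices over singletons are copies of $\widehat{\mathrm{con}}(\mathbb R^d)$, since $\mathrm{con}(U)$ is weakly contractible.

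**Lemma 1.4.** Suppose that $X\setminus U$ is a disjoint union of compact manifolds.

1. The maps $g_s$ identify the singletons of $\mathcal K$ with $\widehat{X\setminus U}$.
2. Let $B$ be a simply connected $d$-manifold of finite type. Suppose that $\widehat{\mathrm{con}}(B)\to\mathcal K$ is an equivalence on slices and identifies $\widehat B$ with a component of the singletons. Then it is an equivalence onto the configurations lying in that component.

*Proof.* Limits of $p$-adic spaces are colimits of algebras. By (C4), the colimits in question are computed on underlying complexes.

For a multi-disc $O$ with centres $s$, duality gives $C^*(X,X\setminus s)\simeq C_{d-*}(O)$. The colimit over $O\subseteq U$ is $C_{d-*}(U)\simeq C_c^*(U)$. Hence $\operatorname{colim}_sC^*(X\setminus s)\simeq C^*(X\setminus U)$, which proves the first claim.

Formula (1) also passes to the colimit. So for every configuration $t$ in $B$, the space $\widehat{B\setminus t}$ is the part of the complement of $t$ in $\mathcal K$ lying over the given component. The other components are unchanged by removing $t$. These complements are the fibres of forgetting a point, and induction on the number of points proves the second claim. ∎

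The next result is an existence counterpart to the Alexander trick of [BW1].

**Proposition 1.5.** Let $x_0\in\operatorname{int}X$. A particle map $\phi\colon\operatorname{int}X\setminus x_0\rightsquigarrow X'$ with a complement structure $g$ extends to a particle map on $\operatorname{int}X$ covering $g_\emptyset$. Every particle map $S^2\setminus x_0\rightsquigarrow S^2$ also extends to $S^2$.

*Proof.* Choose concentric open balls $B_r$ at $x_0$, and put $A_r=\operatorname{int}X\setminus\overline B_r$. Form $\mathcal K$ for $\phi|_{A_r}$, and let $\mathcal K_r$ consist of the configurations in the component corresponding to $\overline B_r$. That component is contractible. Apply Lemma 1.4 to the slice over one of its points: this point is a terminal object of $\mathcal K_r$.

For $S^2$, the set $A_r$ is a disc. The limit defining $\mathcal K$ is then the complement of one point, so $\mathcal K_r:=\mathcal K\simeq\widehat{\mathrm{con}}(\mathbb R^2)$ again has a terminal singleton.

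Let $\mathcal P$ be the poset of multi-discs of the form $O$ or $B_r\sqcup O$, where $x_0\notin O$. An object of $\mathcal K_r$ over $I$ is a natural transformation $\phi\to\chi$ of functors on multi-discs in $A_r$, lying over $\pi_0(-)\subseteq\pi_0(-)\sqcup I$.

Assign the category $\mathcal K_r$ to $B_r\sqcup O$, and the one-object category $\{\phi\}$ to $O$. To an inclusion assign the functor $\chi\mapsto\chi(-\sqcup O')$, where $O'$ is the part of $O$ absorbed by the central ball. Since $g$ extends $\phi$, this respects the chosen components.

We obtain a cocartesian fibration over $\mathcal P$. Its total category maps to $\mathcal C$ by $\chi\mapsto\chi(O)$, and its fibrewise terminal objects define a section. The composite is a functor $\mathcal P\to\mathcal C$ over $\mathrm F$ extending $\phi$. By (C2), it is a particle map on $\operatorname{int}X$.

On $B_r$, both the map it covers and $g_\emptyset$ factor through the contractible space of singletons of $\mathcal K_r$, compatibly on $B_r\setminus x_0$. So they agree. ∎

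## 2. Realization of twistings

In this section $X,X'$ are compact simply connected manifolds of dimension $d\ge4$, and
$$f\colon(X,\partial X)\to(\widehat X',\widehat{\partial X'})$$
is a $p$-equivalence of pairs. Spectra and the fibres of lifting problems are $p$-completed. For a finite set $S$, let $X_S$ be the complement of small open balls around $S$. The map $f|_{\partial X}$ has a standard lift to every $X'\setminus y$.

### The Atiyah equivalence

Let $x\in X$ and $y=f(x)$. By excision, the fibrewise cofibre of $X'\setminus y\to\widehat X'$ has fibre $S^{T_y}\wedge\mathrm{Path}(-,y)_+$. Let $\mathcal L$ be its fibrewise suspension spectrum and $e$ its tautological section. A lift to $X'\setminus y$ gives a nullhomotopy of $e$, so $f^*e$ is trivialized on $\partial X$. Atiyah duality gives
$$\Gamma(X,\partial X;f^*\mathcal L)\simeq S^{T_y-T_x},\tag{2}$$
with inverse the inclusion of sections supported near $x$.

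Thus $f^*e$ is a stable equivalence $\mathrm{At}_x\colon S^{T_x}\to S^{T_y}$ of degree $\deg f$. For a homotopy equivalence $f$ it is defined integrally, and it is the equivalence given by uniqueness of the Spivak fibration [Kle].

Fix a twisting $a\colon TX\to f^*TX'$. Let $E(f,x)$ be the space of lifts of $f|_{X_x}$ to $X'\setminus y$ that are standard on $\partial X$ and given by $a_x$ on the sphere around $x$. Such a lift deforms $f^*e$ to a section supported near $x$, namely the suspension of $a_x$. This defines a map
$$E(f,x)\to P(f,x):=\{\text{stable homotopies from }a_x\text{ to }\mathrm{At}_x\}.\tag{3}$$
In particular, the derivative of a particle map of closed manifolds covering $f$ is stably homotopic to $\mathrm{At}$.

Now also fix a stable homotopy $\gamma$ from $a$ to $\mathrm{At}$. For open $U\subseteq\operatorname{int}X$, let $\mathcal E(U)$ be the space of the following data:

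- a particle map $\phi\colon U\rightsquigarrow X'$ with a complement structure $g$ that is standard on $\partial X$;
- homotopies $g_\emptyset\simeq f$ relative to $\partial X$ and $d\phi\simeq a|_U$;
- a homotopy from the resulting family of points of $P(f,x)$, $x\in U$, to $\gamma|_U$.

Suppose that $U$ is a multi-disc with centres $S$. By (C1), $\phi$ is determined by its derivative and by $y=\phi(S)$. Moreover $X\setminus s$ is the pushout of $X\setminus S$ and $U\setminus s$ along $U\setminus S$. So $g$ is determined by a single map $g_S\colon X_S\to X'\setminus y$, prescribed on the whole boundary. We write $\mathcal E(S)$ for $\mathcal E(U)$ in this case.

### Disjunction

**Lemma 2.1.** Suppose that $\partial X\ne\emptyset$ and $|S|=k\ge1$. The cube $J\mapsto\mathcal E(J)$, $J\subseteq S$, is $k(d-2)$-cartesian.

*Proof.* We argue by induction on $k$. Write $S=S'\sqcup x$ and fix a point of $\mathcal E(S')$. It gives $p$-equivalences $g_J\colon X_J\to X'\setminus y_J$ for $J\subseteq S'$. By (2), all the spaces $P(g_J,x)$ are equivalent to $P(f,x)$.

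The fibre $\Phi_J$ of $\mathcal E(J\sqcup x)\to\mathcal E(J)$ is the fibre of $E(g_J,x)\to P(g_J,x)$ over $\gamma_x$. It suffices to prove that the $(k-1)$-cube $\Phi_\bullet$ is $k(d-2)$-cartesian.

*Step 1: two fibrations.* Let $F_J$ be the fibre of $X'\setminus(y_J\sqcup g_J(x))\to X'\setminus y_J$. Let $H_J$ be the fibre of $F_J\to\Omega^\infty\Sigma^\infty F_J$.

The map (3) factors through the space of stable nullhomotopies of $e$ over $X_{J\sqcup x}$, relative to the boundary. This space differs from $P(g_J,x)$ only by a constraint over the ball at $x$. We get a fibration
$$\Phi'_J\to\Phi_J\to\Omega^{\infty+1}\Sigma^\infty F_J,\tag{4}$$
where $\Phi'_J$ is a space of sections over $(X_{J\sqcup x},\partial)$ with fibre $H_J$.

The space $F_J$ is $(d-2)$-connected, so $H_J$ is $(2d-4)$-connected. Since $2d-4\geq d$, each $\Phi_J$ is nonempty and connected. By induction, the limit of the punctured cube is connected too. So we may choose a base point in $\Phi_{S'}$ and study only the based total fibre.

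The base point identifies the target cube with the completion of the source cube. We may therefore assume that $X'=X$ and that all the data are identities. Restricting sections to the balls at $S'\setminus J$ gives a second fibration of cubes
$$\Phi''_J\to\Phi'_J\to\prod_{t\in S'\setminus J}H_J,\tag{5}$$
where $\Phi''_J$ consists of sections over the fixed pair $(X_S,\partial)$.

*Step 2: total fibres.* Since $\partial X\neq\emptyset$, we have $X_J\simeq X\vee\bigvee_JS^{d-1}$ and $F_J\simeq\Sigma^{d-1}(\Omega X_J)_+$. The retractions $X_J\to X_R$ split this suspension as
$$F_J\simeq\bigvee_{R\subseteq J}F^R,$$
compatibly with the maps of the cube.

The algebra $H_*(\Omega X_J;\mathbb F_p)$ is obtained from $H_*(\Omega X;\mathbb F_p)$ by freely adjoining one generator of degree $d-2$ for each element of $J$. The summand $F^R$ corresponds to words involving exactly the letters in $R$. It therefore starts in degree $d-1+|R|(d-2)$. Let $\omega_t$ denote the class of the sphere around $t$. The bottom homotopy group of $F^R$ is generated by the Whitehead products $[\omega_{t_1},[\dots,[\omega_{t_j},\omega_x]]]$, where $t_1,\dots,t_j$ is an ordering of $R$.

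The total fibre of $\Sigma^\infty F_\bullet$ is $\Sigma^\infty F^{S'}$. By the Hilton–Milnor theorem, the homotopy of the total fibre of $F_\bullet$ consists of $\pi_*F^{S'}$ and the basic products of summands whose indices cover $S'$. Hence the total fibre of $H_\bullet$ starts in degree $(k+1)(d-2)+1$.

Call its group in that degree $\Lambda$. For $k=1$, it depends only on the bottom cell of $F_\emptyset$. For $k\ge2$, it is generated by products $[u,v]$ of bottom classes of $F^R$ and $F^{S'\setminus R}$.

The total fibre of the base of (4) starts in degree $k(d-2)$. The factor of the base of (5) indexed by $t$ contributes the loop space of the total fibre of $J\mapsto H_J$, $J\subseteq S'\setminus t$. This also starts in degree $k(d-2)$. Finally, the total fibre of $\Phi''_\bullet$ starts in degree
$$(k+1)(d-2)+1-d=k(d-2)-1,$$
with group $\Lambda$. It remains to show that $\Lambda$ maps to zero in the total fibre of $\Phi_\bullet$.

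*Step 3: the critical group.* The inclusion of a ball containing $S$ induces a map of lifting problems, which is onto on $\Lambda$ by Step 2. So assume that $X$ is a ball.

If $k=1$, then (3) is the completed loop map of $G(d)\to G$, where $G(d)$ is the monoid of self-equivalences of $S^{d-1}$. The map $G(d)\to G$ is $(d-1)$-connected, so $\pi_{d-3}\Phi_\emptyset=0$.

If $k\ge2$, then $\Phi_\bullet$ and $E(g_\bullet,x)$ have the same total fibre. Each direction $t$ of the latter cube has a section, given by extending by the identity from a smaller ball containing $S\setminus t$ but not $t$. So the homotopy groups of the total fibre inject into those of $E(g_{S'},x)$.

The manifold $X_S$ is obtained from its boundary by attaching one arc for each $t\in S$ and one $d$-cell. Hence $E(g_{S'},x)$ is the fibre of a map
$$(\Omega F_{S'})^S\to\Omega^{d-1}F_{S'}.$$
Changing a lift along an arc conjugates the corresponding sphere. On homotopy groups this map is therefore $(b_t)\mapsto\sum\pm[b_t,\omega_t]$.

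Here $\pi_*F_{S'}$ is an ideal of $\pi_*X_S$, the kernel of the split surjection onto $\pi_*X_{S'}$. In a generator $[u,v]$ of $\Lambda$, the class $u$ lies in this ideal and $v$ is an iterated product of the $\omega_t$. The Jacobi identity expresses $[u,v]$ as a sum of terms $[b_t,\omega_t]$ with $b_t$ in the ideal. So it maps to zero. ∎

### The realization theorem

Suppose that $\partial X=Y\sqcup\partial_0X$, where $\partial_0X$ is nonempty and connected and each component of $Y$ is simply connected. We allow $Y=\emptyset$. Assume that $f$ is a product on a collar $Y\times[0,1]$ and maps the complement of the collar to the completed complement of a collar of $Y'\subseteq\partial X'$.

Let $\psi\colon Y\rightsquigarrow Y'$ cover $f|_Y$. By naturality in Lemma 1.2, $\psi\times(0,1)$ has a complement structure on each component of $Y\times[0,1]$, standard on the boundary. Then (3) gives a homotopy from its derivative to $\mathrm{At}$. We call this homotopy *canonical*. It depends only on $\psi$.

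**Theorem 2.2.** Suppose that on the collar $a=d\psi\times\mathbb R$ and $\gamma$ is canonical. Then $\mathcal E(\operatorname{int}X)$ is nonempty.

*Proof.* Put $C_t=Y\times(0,t)$ and $X^t=X\setminus(Y\times[0,t))$ for $0<t\le1$. Extend the complement structure of $\psi\times(0,1)$ by $f$ on $X^1$. Since (2) is compatible with extension by zero, this gives a point of $\mathcal E(C_1)$.

Let $\mathcal U$ be the poset of open sets $C_t\sqcup O$ with $O$ a multi-disc. Let $\mathcal G(C_t\sqcup O)$ be the fibre of $\mathcal E(C_t\sqcup O)\to\mathcal E(C_t)$ over this point. By (C3), it suffices to show that $\lim_{\mathcal U}\mathcal G\neq\emptyset$.

We claim that $\mathcal G(C_t\sqcup O)$ is the space $\mathcal E(O)$ formed for $X^t$. We have $\mathrm{con}(C_t\sqcup O)=\mathrm{con}(C_t)\times\mathrm{con}(O)$. So an extension of the particle map is a functor $\mathrm{con}(O)\to\mathcal K$, where $\mathcal K$ is formed for $C_t$. This functor covers $f$, so by Lemma 1.4 it is a particle map into $X'^{\,t}$.

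An extension of the complement structure similarly consists of maps from $X^t\setminus s$ into complements in $\mathcal K$, prescribed on the boundary, together with lifts over the components corresponding to $Y$. The latter form a contractible space, since those components are unchanged by removing points. This proves the claim, and so Lemma 2.1 applies to $\mathcal G$.

Let $\mathcal U_k\subseteq\mathcal U$ consist of the sets with at most $k$ discs. We have $\lim_{\mathcal U_0}\mathcal G\simeq *$, and we show that every $z\in\lim_{\mathcal U_{k-1}}\mathcal G$ extends to $\mathcal U_k$.

The extensions form the limit over $\mathcal U_k$ of a presheaf $\mathcal H$, the fibre over $z$ of the map from $\mathcal G$ to its right Kan extension from $\mathcal U_{k-1}$. This presheaf is contractible on $\mathcal U_{k-1}$. On a set with $k$ discs, it is a total fibre of the cube in Lemma 2.1, hence $(k(d-2)-1)$-connected. Its Postnikov tower gives obstructions in
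$$H^{i+1}(\mathcal U_k;\pi_i\mathcal H),\qquad i\ge k(d-2).$$

Since $\mathrm{Conf}(X,k)$ is simply connected, $\pi_i\mathcal H$ is given by an $\mathfrak S_k$-module $A$. Put $\overline U=(U\cup Y)/Y$, with a disjoint base point if $Y=\emptyset$, and let $\Delta$ denote the fat diagonal. On $\mathcal U_k$, the presheaf
$$U\mapsto\widetilde C^*(\overline U^{\wedge k}/\Delta;A)^{h\mathfrak S_k}$$
is equivalent to $\pi_i\mathcal H$. Indeed, only the components with exactly one point in each of $k$ discs contribute. By Seifert–van Kampen, its limit is its value on $\operatorname{int}X$.

Now $H^j(X,Y)=H_{d-j}(X,\partial_0X)$ vanishes for $j\ge d-1$ and all constant coefficients. The space $X/Y$ is a wedge of circles and a simply connected space, so it has the homotopy type of a complex of dimension at most $d-2$. Hence $(X/Y)^{\wedge k}/\Delta$ is equivalent to a based free $\mathfrak S_k$-complex of dimension at most $k(d-2)$. All the obstruction groups vanish. ∎

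## 3. Existence of twistings

We use the following facts from surgery theory [Wal, KS, FQ, MM].

- The space $Top(r)/Top(n)$ is $(n-1)$-connected for $n<r\le\infty$.
- The space $G/Top$ is simply connected, and the surgery obstruction identifies $\pi_m(G/Top)$ with $L_m$. This group is $\mathbb Z,0,\mathbb Z/2,0$ for $m\equiv0,1,2,3\pmod 4$.
- The surgery obstruction is a bordism invariant, unchanged by multiplication with $\mathbb{CP}^{2i}$. It is the only obstruction to simply connected topological surgery in dimensions at least four.
- For odd $p$, we have $(G/Top)_{(p)}\simeq BSO_{(p)}$.

### Extension over the top cell

For a topological Euclidean space $V$, let $\mathcal Q(V)$ be the space of triples $(V',a,t)$. Here $V'$ is a Euclidean space, $a\colon V\to V'$ is a twisting, and $t$ is a stable equivalence $S^V[1/p]\simeq S^{V'}[1/p]$. We require that $a$ and $t$ have degree one for a common choice of orientations.

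By Lemma 1.2, $\mathcal Q$ is a functor on the category $\mathcal J$ of Euclidean spaces in which a morphism $V\to V_1$ is a decomposition $V\times V_2\cong V_1$. Since $BSG\simeq BSG^\wedge_p\times BSG[1/p]$, the difference $V'-V$ defines a natural transformation to a constant functor,
$$\nu\colon\mathcal Q(V)\to G/Top.$$

For a homotopy equivalence $f\colon Y\to Y'$, write $\nu(f)=(f^*TY'-TY,\mathrm{At})$ for its normal invariant. A section of $\mathcal Q(TY)$ over a closed manifold $Y$ with simply connected components is *integrable* if it is homotopic to $(f^*TY',d\psi,\mathrm{At}[1/p])$ for a particle map $\psi$ covering a homotopy equivalence $f$. By (3), its image under $\nu$ is then $\nu(f)$.

**Proposition 3.1.** Let $W$ be a compact simply connected $d$-manifold whose boundary $Y$ has simply connected components. Assume that $d\ge5$, or that $d=4$ and $Y=\emptyset$. Let $W_0$ be the complement of an open ball. Let $\theta$ be a section of $\mathcal Q(TW)$ over $W_0$ whose restriction to $Y$ is the stabilization of an integrable section. Then $\theta$ extends over $W$. If $W$ is closed, the extension can be chosen integrable.

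*Proof.* Write $\theta=(\xi',a,t)$, and let $f_Y$ and $\psi$ integrate it on $Y$. The canonical homotopy identifies $\nu(\theta)|_Y$ with $\nu(f_Y)$.

The restriction of $\nu(\theta)$ to the boundary of the ball is bordant to a homotopy equivalence, so it vanishes in $L_{d-1}$. Hence $\nu(\theta)$ extends over $W$. After changing the extension by an element of $L_d$, its surgery obstruction is zero. Surgery relative to $Y$ gives a homotopy equivalence $f\colon W\to W'$ extending $f_Y$, together with a homotopy $\nu(f)\simeq\nu(\theta)$ on $W_0$ extending the given one.

Since $(W_0,Y)$ has homotopy dimension at most $d-2$, the resulting stable isomorphism $\xi'\cong f^*TW'$ destabilizes relative to $Y$. We may assume that $f$ respects balls in $W$ and $W'$ and their complements. The hypotheses of Theorem 2.2 then hold on $W_0$.

Cone off the boundary sphere in the resulting complement structure and apply Proposition 1.5. We obtain a particle map $\phi$ on $\operatorname{int}W$ that covers $f$ and whose derivative extends $a$. The required extension is $(f^*TW',d\phi,\mathrm{At}[1/p])$. ∎

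### A universal example

We construct a CW complex $\mathcal Z$, with maps $\mathcal Z^i\to\mathcal Q(\mathbb R^{i+2})$ from its skeleta that are compatible with stabilization. Start with $\mathcal Z^0=\mathcal Z^1=*$, mapping to the identity twisting. Attach an $i$-cell for every based map $S^{i-1}\to\mathcal Z^{i-1}$ and every nullhomotopy of its image in $\mathcal Q(\mathbb R^{i+2})$.

The complex $\mathcal Z$ is simply connected, and it has a map $\nu\colon\mathcal Z\to G/Top$. For $m\geq2$, the construction gives:

- **(Z1)** The map $\pi_m\mathcal Z^m\to\pi_m\mathcal Q(\mathbb R^{m+2})$ is onto.
- **(Z2)** A sphere $S^m\to\mathcal Z^m$ that is null in $\mathcal Q(\mathbb R^{m+3})$ is null in $\mathcal Z$.

Let $\mathcal R$ be the left Kan extension of $i\mapsto\mathcal Z^i$ along $\mathbb N\to\mathcal J$, $i\mapsto\mathbb R^{i+2}$. There are natural maps $\mathcal Z\leftarrow\mathcal R(V)\to\mathcal Q(V)$ over $G/Top$.

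**Lemma 3.2.** If $\dim V=r\ge4$, then $\mathcal R(V)$ is simply connected and $\mathcal R(V)\to\mathcal Z$ is $(r-2)$-connected.

*Proof.* The space $\mathcal R(V)$ has one piece $D^i\times\mathcal J(\mathbb R^{i+2},V)$ for each $i$-cell of $\mathcal Z$. For $i\le r-2$, the second factor is $Top(r)/Top(r-i-2)$, which is $(r-i-3)$-connected. For $i>r-2$ it is empty. So $\mathcal R(V)$ is simply connected, and each cell contributes relative homology only in degrees at least $r-1$. ∎

Let $\Omega_m(\mathcal Z)$ be smooth oriented bordism. Let $h\colon\pi_m\mathcal Z\to\Omega_m(\mathcal Z)$ be the Hurewicz map, and let $s\colon\Omega_m(\mathcal Z)\to L_m$ be the surgery obstruction.

**Proposition 3.3.** For $m\ge2$ there is a homomorphism $\int\colon\Omega_m(\mathcal Z)\to\pi_m\mathcal Z$ with $\int\circ\,h=\mathrm{id}$ and $\nu_*\circ\int=s$.

*Proof.* Let $m\ge4$. Consider $u\colon Y\to\mathcal Z$, where $Y$ is a closed simply connected $m$-manifold, and let $Y_0$ be the complement of a ball. Call $u$ *integrable* if there are

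- a lift $u_0$ of $u|_{Y_0}$ to $\mathcal R(TY)$,
- an integrable section $\theta$ of $\mathcal Q(TY)$ extending the image of $u_0$, and
- a lift $u_1$ of $u$ to $\mathcal R(TY\oplus\mathbb R^3)$ extending $u_0$,

such that the images of $\theta$ and $u_1$ in $\mathcal Q(TY\oplus\mathbb R^3)$ are homotopic relative to $Y_0$. Disjoint unions of integrable maps form a subgroup $\mathcal I_m\subseteq\Omega_m(\mathcal Z)$, and $s$ vanishes on it. We show that $\pi_m\mathcal Z\oplus\mathcal I_m\to\Omega_m(\mathcal Z)$ is bijective. Then $\int$ is the first projection.

*Surjectivity.* Every class has a representative $u\colon Y\to\mathcal Z$ with $Y$ simply connected. The space $Y_0$ has homotopy dimension at most $m-2$, so Lemma 3.2 gives $u_0$. Proposition 3.1 then gives $\theta$.

By Lemma 3.2, $u_0$ extends over $Y$ in $\mathcal R(TY\oplus\mathbb R^2)$. The image of this extension differs from $\theta$ by an element of $\pi_m\mathcal Q(\mathbb R^{m+2})$. By (Z1), we can cancel the difference by changing the lift on the top cell. This makes $u$ integrable and changes its bordism class by an element of the image of $h$.

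*Injectivity.* Suppose that $h(\alpha)$ is represented by a disjoint union $u\colon Y\to\mathcal Z$ of integrable maps. There is a simply connected $(m+1)$-manifold $W$ with boundary $Y$, and an extension of $u$ to $W_0$ that restricts to $\alpha$ on the inner sphere.

The pair $(W_0,Y)$ has a cell structure of dimension at most $m-1$. Its attaching maps can be chosen to miss the top cells of $Y$. Thus $W_0\simeq Y\cup_{Y_0}K$, where $(K,Y_0)$ has dimension at most $m-1$.

By Lemma 3.2, $u_0$ extends to a lift of $u|_K$ to $\mathcal R(TW)$. Its image and $\theta$ glue to a section of $\mathcal Q(TW)$ over $W_0$. By Proposition 3.1, this section extends over $W$.

After adding $\mathbb R^2$, the section over $W_0$ comes from a lift of $u$ to $\mathcal R(TW\oplus\mathbb R^2)$, by the condition on $u_1$. So some lift of $\alpha$ to $\mathcal R(\mathbb R^{m+3})$ is null in $\mathcal Q(\mathbb R^{m+3})$. Such lifts are unique up to homotopy by Lemma 3.2, and one of them factors through $\mathcal Z^m$. Now (Z2) gives $\alpha=0$.

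For $m=3$, the same argument with $Y=\emptyset$ shows that $h$ is injective. It is surjective by the Hurewicz theorem. For $m=2$ it is an isomorphism. ∎

### Galois symmetry

The pro-$p$ Grothendieck–Teichmüller group acts on the completed little 2-discs operad, and hence on $\widehat{\mathrm{con}}(\mathbb R^2)$. The degree of this action is the cyclotomic character, which is onto $\mathbb Z_p^\times$. This is due to Drinfeld; see [BH, Theorem E].

**Lemma 3.4.** There is a map $u\colon\mathbb{CP}^2\to\mathcal Z$ whose surgery obstruction is prime to $p$. If $p=2$, its restriction $\kappa\in\pi_2\mathcal Z$ satisfies $\nu_*\kappa\neq0$ and $2\kappa=0$.

*Proof.* We first show that restriction to two points identifies $\mathcal A_2^0$ with $K(\mathbb Z_p,1)$. The completed configuration spaces of $\mathbb R^2$ are aspherical [BH], so $\mathcal A_2^0$ is aspherical. A loop in it is a natural family of elements $z_I$ of the completed pure braid groups.

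Suppose that the family is trivial on sets of size $n-1\ge2$. Naturality for the collision of two points shows that, for $|I|=n$, the element $z_I$ is a $p$-adic power of the twist of those two points. Forgetting the other points shows that the exponent is zero. So $\pi_1\mathcal A_2^0$ injects into $\mathbb Z_p$. The image is closed and contains the rotation, so it is everything.

Put $q=5$, or $q=7$ if $p=5$, and choose $\sigma\in\mathcal A_2$ of degree $q$. For an oriented plane $\ell$, the map $z\mapsto z^q$ of circles lifts uniquely to a twisting $\sigma_\ell\colon\ell\to\ell^{\otimes q}$ in the component of $\sigma$.

Let $\mathcal Q'$ be defined like $\mathcal Q$, but without $t$. On the Grassmannian of oriented planes, define
$$v\colon\mathrm{Gr}_2^+(\mathbb R^n)\to\mathcal Q'(\mathbb R^n),\qquad \ell\mapsto\big(\ell^{\otimes q}\oplus\ell^\perp,\ (\sigma_\ell\times\ell^\perp)\circ(\sigma^{-1}\times\mathbb R^{n-2})\big).$$
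These maps are based and compatible with stabilization.

Over $\mathbb{CP}^2\subseteq\mathrm{Gr}_2^+(\mathbb R^6)$, the real bundle $\ell^{\otimes q}-\ell$ is $q^2-1$ times a generator of $\widetilde{KO}(\mathbb{CP}^2)=\mathbb Z$. It is stably fibre homotopy trivial, since $\widetilde J(\mathbb{CP}^2)=\mathbb Z/24$. So $v$ lifts to compatible maps $\mathbb{CP}^1\to\mathcal Q(\mathbb R^4)$ and $\mathbb{CP}^2\to\mathcal Q(\mathbb R^6)$. These define $u$. By the signature theorem, its surgery obstruction is $\pm(q^2-1)/24$, which is prime to $p$.

Let $p=2$. The map $\nu u$ factors through $G/O$. If $\nu_*\kappa$ were zero, then $\nu u$ would factor through a map $S^4\to G/O$, because $\pi_2(G/O)=\pi_2(G/Top)$. Its obstruction would then be even by Rochlin's theorem. So $\nu_*\kappa\ne0$.

The fibre $SG[1/2]$ of $\mathcal Q\to\mathcal Q'$ is 2-connected. The sphere $S^2=\mathrm{Gr}_2^+(\mathbb R^3)$ represents twice $\mathbb{CP}^1$ in $\pi_2\mathrm{Gr}_2^+(\mathbb R^5)$, as Euler classes show. By (Z2), it remains to prove that $v\colon S^2\to\mathcal Q'(\mathbb R^3)$ is null.

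By Proposition 1.5, $\sigma$ extends to $\overline\sigma\colon S^2\rightsquigarrow S^2$. Its derivative has degree $q$, so comparison of Euler classes shows that $\overline\sigma$ covers a map of degree $q$. The derivative is therefore a twisting $TS^2\to(TS^2)^{\otimes q}$ in the component of $\sigma$. It is homotopic to $\sigma_{TS^2}$, because $H^1(S^2;\mathbb Z_p)=0$.

Finally, $\overline\sigma\times(0,1)$ is a particle map of the punctured 3-ball, with a complement structure obtained by coning. By Proposition 1.5 it extends over the centre. So its derivative extends over the ball, and $v$ is null. ∎

### Lifting spherical equivalences

**Theorem 3.5.** Let $K$ be a connected CW complex of dimension at most $d-2$, where $d\ge4$. Let $\xi$ be an oriented Euclidean bundle and $\xi'$ a completed bundle over $K$, both of rank $d$. Every equivalence $\beta$ between their $p$-complete stable spherical fibrations is induced by a twisting $\xi\to\xi'$.

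*Proof.* We first show that $\nu\colon\mathcal Z_{(p)}\to(G/Top)_{(p)}$ has a section. Consider the classes
$$\int[\mathbb{CP}^2\times\mathbb{CP}^{2i},u],\qquad\int[S^2\times\mathbb{CP}^{2i},\kappa],$$
the latter for $p=2$ only. By Proposition 3.3 and Lemma 3.4, they map to generators of the nonzero $p$-localized $L$-groups. Those of the second kind have order two. So $\nu$ is split surjective on $p$-local homotopy groups.

Let $p=2$. The unit of $MSO_{(2)}$ factors through $H\mathbb Z_{(2)}$. By Proposition 3.3, the ordinary Hurewicz maps of $\mathcal Z_{(2)}$ are therefore split injective, so $\mathcal Z_{(2)}$ is a product of Eilenberg–Mac Lane spaces. We can then realize the splittings by a map $\prod_mK((L_m)_{(2)},m)\to\mathcal Z_{(2)}$. Its composite with $\nu$ is an equivalence, which gives the section.

Let $p$ be odd. The $p$-local homology of $G/Top$ is free and concentrated in degrees divisible by four. So it is generated by oriented manifolds, and an obstruction class to a section vanishes as soon as it vanishes on them. Its value on a manifold $Y$ is represented by the boundary sphere of a lift of $Y_0$ to $\mathcal Z_{(p)}$. This sphere is null-bordant, so it is null-homotopic by Proposition 3.3. The homotopy groups of the fibre of $\nu$ inject into those of $\mathcal Z_{(p)}$, so the obstruction vanishes.

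We turn to $\beta$. Since $\dim K\le d-2$, we can write $\xi=\mathbb R^2\times\xi''$. So $\xi$ has self-twistings of every degree in $\mathbb Z_p^\times$, and we may assume that $\beta$ has degree one. The pair $(\xi',\beta)$ is then determined up to homotopy by its class in $[K,(G/Top)^\wedge_p]$.

Use the section to lift this class to $\mathcal Z^\wedge_p$. By Lemma 3.2, it lifts further to a section of the fibrewise completion of $\mathcal R(\xi)$. The map
$$\mathcal R(V)\to\operatorname{fib}\big(BSTop(d)^\wedge_p\to B\mathcal A_d^0\big),$$
where the fibre is taken over $V$, has $p$-complete target and so extends over the completion. We obtain a completed bundle and a twisting from $\xi$ to it. They have the same class as $(\xi',\beta)$, which proves the theorem. ∎

## 4. Proofs of the main theorems

*Proof of Theorem A.* The given data are a $p$-equivalence of pairs $f\colon(N,\partial N)\to(\widehat M,\widehat{\partial M})$.

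Suppose first that the boundaries are nonempty. Then $N$ has homotopy dimension at most $d-2$. Theorem 3.5 gives a twisting $TN\to f^*TM$ inducing $\mathrm{At}$. Theorem 2.2, with $Y=\emptyset$, gives a particle map $\phi$ covering $f$.

Suppose now that the manifolds are closed, and remove balls to obtain $N_0$ and $M_0$. The map $\widehat M_0\to\widehat M$ is $(d-1)$-connected, so $f|_{N_0}$ lifts to a $p$-equivalence $N_0\to\widehat M_0$. The top cell of $N$ represents a generator of $\pi_d(\widehat M,\widehat M_0)=\mathbb Z_p$. So $f$ is obtained by coning off a $p$-equivalence of pairs from $(N_0,S^{d-1})$. Apply the previous case and then Proposition 1.5. Again we obtain $\phi\colon N\rightsquigarrow M$ covering $f$.

By (1), $\phi$ induces $p$-equivalences on the fibres of forgetting a point. By induction it does so on all configuration spaces. By (C1), it is an equivalence
$$\widehat{\mathrm{con}}(N)\simeq\widehat{\mathrm{con}}(M).$$
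This is the asserted system of equivalences of cochain algebras. ∎

*Proof of Theorem B.* In dimensions at most three the manifolds are spheres or balls, so assume that $d\ge4$. Let $f\colon N\to M$ be the homotopy equivalence. For each $p$, choose a particle map $\phi_p$ covering $f$. Its derivative has degree one for the orientations matched by $f$.

Filter $\pi_m\mathrm{Conf}(N,n)$ by the kernels of the projections to the first $j$ points, and likewise for $M$. The graded pieces are subquotients of the groups $\pi_m(N\setminus\{j\text{ points}\})$.

For $j\geq1$, this punctured manifold is a wedge of spheres around punctures and a complex of dimension at most $d-2$. On the spheres, $\phi_p$ has degree one. On the complex, it is the unique lift of $f$. So for each $j$, all the $\phi_p$ induce the completion of one and the same integral equivalence.

Subgroups of finitely generated abelian groups are closed in the profinite topology. It follows that the $\phi_p$ induce the completions of one integral isomorphism on the graded pieces. Lemma A.1 now applies to the unordered configuration spaces. Passing to universal covers gives the equivariant equivalence. ∎

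## Appendix A. From all primes to the integers

The following is a Hasse principle in the style of [Sul]. Let $X,Y$ be connected finite-dimensional complexes with the same finite fundamental group $\Sigma$ and finitely generated homotopy groups. Let $\overline Y$ be the fibrewise profinite completion of $Y\to B\Sigma$.

Suppose that for $m\ge2$ the groups $\pi_mX$ and $\pi_mY$ have finite filtrations, and fix isomorphisms between the associated graded groups. Call a based map to $Y$ or to $\overline Y$ *good* if it is the identity on $\Sigma$, preserves the filtrations, and induces the fixed isomorphisms. We use the same word for maps of Postnikov sections.

**Lemma A.1.** If there is a good map $X\to\overline Y$, then $X\simeq Y$ over $B\Sigma$.

*Proof.* Let $I_m$ and $\overline I_m$ be the sets of good homotopy classes from $P_mX$ to $P_mY$ and to $P_m\overline Y$. The second is a nonempty torsor under a profinite group [Sul]. We show by induction that $I_m$ has dense image in $\overline I_m$ and is a torsor under a polycyclic group. The case $m=1$ is trivial.

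Let $J$ be the set of $\Sigma$-equivariant filtered homomorphisms $\pi_mX\to\pi_mY$ inducing the fixed isomorphism. Let $\overline J$ be its profinite analogue. These sets are defined by inhomogeneous linear equations in a finitely generated abelian group, so $J$ is dense in $\overline J$. Its elements are isomorphisms, and it is a torsor under a finitely generated nilpotent group. Hence $I_{m-1}\times J$ is a torsor under a polycyclic group $\Gamma$.

A pair in $I_{m-1}\times J$ lifts to $I_m$ exactly when it carries the $k$-invariant $k_X$ to $k_Y$ in the finitely generated group
$$H=H^{m+1}(P_{m-1}Y;\pi_mY).$$
Let $\overline c\in\overline I_{m-1}\times\overline J$ come from $\overline I_m$. Every neighbourhood of $\overline c$ contains a coset $\Gamma'c$ of a finite-index subgroup, with $\overline c$ in its closure. So $k_Y$ lies in the profinite closure of the orbit $\Gamma'ck_X$. This orbit is closed, because the polycyclic group $H\rtimes\Gamma'$ is conjugacy separable [For]. Thus some element of $\Gamma'c$ lifts to $I_m$.

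The lifts of a given pair are permuted transitively by the finitely generated group $H^m(P_{m-1}Y;\pi_mY)$, or by its completion in the profinite case. By compactness, $I_m$ is dense in $\overline I_m$. Its structure group is an extension of a subgroup of $\Gamma$ by a finitely generated abelian group, hence is polycyclic. This completes the induction.

For $m$ larger than both dimensions, any element of $I_m$ gives the required equivalence. ∎
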